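\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{typearea}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{conj}[teo]{Conjecture}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\oQ}{\overline{\QQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fd}{\mathfrak{d}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ol}{\overline}

\title[Frobenius fields and the field of moduli]{Frobenius fields of elliptic curves and imaginary quadratic subfields of the field of moduli}
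\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field and let $E$ be an elliptic curve over a number field such that $\QQ(j(E))$ contains $K$. We prove that $K$ is the Frobenius field of $E$ at infinitely many primes of ordinary reduction, with at most finitely many exceptional $j$-invariants in each degree. The number of such primes of norm at most $X$ is $\gg \log X/(\log\log X)^2$.

This gives the qualitative Lang--Trotter conjecture for $K$ for almost all elliptic curves over any number field containing $K$. For $K=\QQ(i)$, it holds for every elliptic curve over $K$ with irrational $j$-invariant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Prologue and motivation}
Let $E$ be an elliptic curve over a number field, and let $v$ be a prime of good reduction. If the reduction $E_v$ is ordinary, then its Frobenius endomorphism generates an imaginary quadratic field, called the \textit{Frobenius field} of $E$ at $v$. This field is the geometric endomorphism algebra of $E_v$. For an imaginary quadratic field $K$, set
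\[
\pi_E(X;K):=\#\{v : \Nm v\le X,\ E_v \text{ is ordinary with Frobenius field } K\}.
\]
When $E$ is defined over $\QQ$ and has no complex multiplication, Lang and Trotter \cite{LT} predict that $\pi_E(X;K)$ grows like a constant times $\sqrt X/\log X$. We are concerned with the qualitative form of this prediction. Over an arbitrary number field it is recorded by Charles, after Corollary~1.2 of the arXiv version of \cite{Charles}.

\begin{conj}\label{ConjLT}
Let $E$ be an elliptic curve without complex multiplication over a number field, and let $K$ be an imaginary quadratic field. Then $K$ is the Frobenius field of $E$ at infinitely many primes of ordinary reduction.
\end{conj}

Much is known about upper bounds for $\pi_E(X;K)$; see \cite{CFM, Zywina, TZ}. In the other direction, Elkies \cite{Elkies87, Elkies89} proved that $E$ has infinitely many \textit{supersingular} primes if its field of definition has a real place. Charles \cite{Charles} proved that any two elliptic curves over a number field become geometrically isogenous modulo infinitely many primes. Taking one of them to have complex multiplication, he obtained an alternative: either $E$ has infinitely many supersingular primes, or Conjecture~\ref{ConjLT} holds for $E$ and all $K$. His argument does not decide between the two. For curves over $\QQ$, Wang \cite{Wang} has recently studied lower bounds for a related function, which counts reductions with prescribed complex multiplication. We have not found in the literature a pair $(E,K)$ for which Conjecture~\ref{ConjLT} is proved.

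The difficulty is the following. The primes to be counted divide the values at $j(E)$ of the class polynomials of the orders of $K$. But supersingular primes divide these values too, and estimates of size do not tell the two kinds apart. In this article we separate them when $K\subseteq\QQ(j(E))$. Such a field has no real place, so our curves are disjoint from those of Elkies.

\subsection{Main results}
We view all number fields inside $\CC$.

\begin{teo}\label{ThmMain}
Let $K$ be an imaginary quadratic field and let $n\ge 1$. There is a finite set $\mathcal E(K,n)\subseteq\oQ$ with the following property. Let $E$ be an elliptic curve over a number field, with invariant $j$, such that
\[
K\subseteq \QQ(j),\qquad [\QQ(j):K]=n,\qquad j\notin \mathcal E(K,n).
\]
Then $E$ has no complex multiplication, and for $X$ large we have
\begin{equation}\label{EqMain}
\pi_E(X;K)\gg_{E} \frac{\log X}{(\log\log X)^2}.
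\end{equation}
In particular Conjecture~\ref{ConjLT} holds for $(E,K)$.
\end{teo}

A number field $k$ has finitely many subfields, and the elements of a proper subfield have density zero in $k$ when ordered by height. Hence we have:

\begin{cor}\label{CorAlmostAll}
Let $k$ be a number field containing $K$. The bound \eqref{EqMain} holds for every elliptic curve over $k$ whose invariant lies outside a finite set and outside the subfields of $k$ not containing $K$. In particular it holds for $100\%$ of the invariants $j\in k$.
\end{cor}

In the first case we can show that the exceptional set is empty.

\begin{teo}\label{ThmGauss}
The bound \eqref{EqMain} holds with $K=\QQ(i)$ for every elliptic curve whose invariant lies in $\QQ(i)\smallsetminus\QQ$.
\end{teo}

We expect that $\mathcal E(K,n)$ can always be taken empty, but we do not prove this. We do not treat the case $K\not\subseteq\QQ(j)$, which includes $j\in\QQ$. Also, \eqref{EqMain} is far below the conjectured order of magnitude.

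\subsection{Balanced invariants}
Let $H_f$ be the class polynomial of the order of conductor $f$ in $K$. Take the norm of $H_f(j)$ from $\QQ(j)$ to $K$ and divide it by its complex conjugate. The supersingular primes dividing $H_f(j)$ lie above inert or ramified primes of $K$, so they cancel in this quotient. After a correction for the denominator of $j$, we get an element $\alpha_f\in K^*$ whose prime factors all come from ordinary primes with Frobenius field $K$. We call $j$ \textit{balanced} if every $\alpha_f$ is a root of unity; see Definition~\ref{DefBalanced}.

Theorem~\ref{ThmMain} is the combination of two statements.

\begin{teo}[{see Theorem~\ref{ThmEuclid}}]\label{ThmEuclidIntro}
If $K\subseteq\QQ(j)$ and $j$ is not balanced, then \eqref{EqMain} holds for every elliptic curve with invariant $j$ over a number field.
\end{teo}

\begin{teo}[{Theorem~\ref{ThmFinite}}]
There are only finitely many balanced $j$ of each degree.
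\end{teo}

To prove the first one, we reduce the singular moduli modulo an auxiliary inert prime $\ell$, where they become supersingular. A power residue symbol of $\alpha_{fq}$ modulo $\ell$ is then governed by the Hecke operator $T_q$ on the supersingular points. If $\alpha_f$ is not a root of unity, this forces the same property for $\alpha_{fq}$ for a positive density of primes $q$, and each such $q$ yields a new prime. To prove the second one, we deform a balanced invariant and contradict Andr\'e's theorem \cite{Andre} on pairs of singular moduli.

The use of class polynomials and residue symbols to produce new primes is due to Elkies \cite{Elkies87}. Supersingular reduction is used to detect the non-triviality of classes built from CM points by Cornut \cite{Cornut} and Vatsal \cite{Vatsal}. Primes $q$ for which $T_q$ is congruent to $2$ appear in Serre \cite{Serre76}. Common zeros of values of class polynomials over function fields are studied by Campagna and Dill \cite{CD}.

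\subsection{Organization of the article}
The elements $\alpha_f$ are defined in $\mathsection$\ref{SectionAlpha}. In $\mathsection$\ref{SectionAuxiliary} we construct the auxiliary primes $\ell$ and $q$, and in $\mathsection$\ref{SectionEuclid} we use them to prove Theorem~\ref{ThmEuclidIntro}. The finiteness of balanced invariants is proved in $\mathsection$\ref{SectionFinite}, which is independent of the two preceding sections and ends with the proof of Theorem~\ref{ThmMain}. Finally $\mathsection$\ref{SectionGauss} treats the field $\QQ(i)$.

\section{Singular moduli and balanced invariants}\label{SectionAlpha}
In this section we fix the notation, define the elements $\alpha_f$, and relate them to Frobenius fields. From now on $K$ is a fixed imaginary quadratic field of discriminant $d<0$. A bar denotes complex conjugation.

\subsection{Singular moduli}
For $f\ge1$, let $\cO_f$ be the order of conductor $f$ in $K$, and let $Z_f$ be the set of invariants of complex elliptic curves with endomorphism ring $\cO_f$. We view $Z_f$ as a divisor on the affine line, and call its points the \textit{$K$-singular moduli of conductor $f$}. Set
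\[
h_f:=\#Z_f,\qquad H_f(X):=\prod_{x\in Z_f}(X-x).
\]
Then $H_f\in\ZZ[X]$ is irreducible and has a real root, and $h_1$ divides $h_f$; see \cite{Cox}. We will use the following theorem of Deuring \cite[Ch.~13, $\mathsection$4, Thm.~12]{Lang}.

\begin{teo}[Deuring]\label{ThmDeuring}
Let $x\in Z_f$, and reduce $x$ modulo a prime of $\oQ$ above $p$.
\begin{enumerate}
\item[(i)] If $p$ does not split in $K$, the reduction is a supersingular invariant.
\item[(ii)] If $p$ splits in $K$, the reduction is the invariant of an ordinary curve with endomorphism ring $\cO_{f'}$, where $f'$ is the prime-to-$p$ part of $f$.
\end{enumerate}
\end{teo}

Let $\Phi_N\in\ZZ[X,Y]$ be the $N$-th modular polynomial. For a prime $q$ and a point $x$ of the affine line over an algebraically closed field, let $T_q[x]$ be the divisor of zeros of the monic polynomial $\Phi_q(x,Y)$. It has degree $q+1$. We extend $T_q$ to divisors by linearity.

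\begin{lem}\label{LemHecke}
Let $q\nmid f$ be a prime which is inert in $K$. Then $T_qZ_f=wZ_{fq}$ for a positive integer $w$, and $wh_{fq}=(q+1)h_f$.
\end{lem}
\begin{proof}
The ring $\cO_f/q\cO_f$ is a field. So on a curve with endomorphism ring $\cO_f$, no subgroup of order $q$ is stable under $\cO_f$, and the quotient by such a subgroup has conductor $fq$. Thus $T_qZ_f$ is an effective divisor defined over $\QQ$ and supported on $Z_{fq}$, which is a single Galois orbit. This gives the first equality. The second follows by taking degrees.
\end{proof}

\subsection{The elements $\alpha_f$}\label{SubsectionAlpha}
We say that $j\in\oQ$ is \textit{admissible of degree $n$} if $k:=\QQ(j)$ contains $K$ and $[k:K]=n$. Fix such a $j$. Since $k$ has no real embedding, $j$ is not a singular modulus, for $K$ or for any other field.

Let $F\in K[X]$ be the minimal polynomial of $j$ over $K$. Then $F\ol F$ is the minimal polynomial of $j$ over $\QQ$. So $F$ and $\ol F$ are coprime, and neither vanishes at a singular modulus. For a divisor $Z=\sum n_x[x]$ supported on singular moduli, set
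\[
\rho(Z):=\prod_x\left(F(x)/\ol F(x)\right)^{n_x}.
\]
As $\prod_{x\in Z_f}F(x)=\pm\Nm_{k/K}H_f(j)$, we have
\begin{equation}\label{EqRho}
\rho(Z_f)=\Nm_{k/K}H_f(j)\,\big/\,\ol{\Nm_{k/K}H_f(j)}\in K^*.
\end{equation}

Let $\Fd\subseteq\cO_k$ be the denominator ideal of $j$. Since $H_f$ is monic with integer coefficients, the denominator ideal of $H_f(j)$ is $\Fd^{h_f}$. So
\[
\Fc_f:=H_f(j)\,\Fd^{h_f}
\]
is an integral ideal prime to $\Fd$. Set $\Fa_f:=\Nm_{k/K}\Fc_f$ and $\Fb:=\Nm_{k/K}\Fd$. As $h_1$ is the class number of $K$, we can fix a generator $\beta$ of $(\ol\Fb/\Fb)^{h_1}$. It satisfies $\beta\ol\beta=1$.

\begin{defini}\label{DefBalanced}
For $f\ge1$, set
\[
\alpha_f:=\rho(Z_f)\,\beta^{-h_f/h_1}\in K^*.
\]
The admissible number $j$ is called \textbf{balanced} if $\alpha_f$ is a root of unity for every $f\ge1$.
\end{defini}

By \eqref{EqRho}, we have
\begin{equation}\label{EqAlphaIdeal}
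\alpha_f\cO_K=\Fa_f/\ol{\Fa}_f\qquad\text{and}\qquad\alpha_f\ol{\alpha}_f=1.
\end{equation}
The units of $K$ are roots of unity of order dividing $12$. So the definition does not depend on the choice of $\beta$. Moreover, eliminating $\beta$, we see that a balanced $j$ satisfies
\begin{equation}\label{EqBalanced}
\rho(Z_f)/\rho(Z_1)^{h_f/h_1}\in\cO_K^*\qquad\text{for all } f\ge1.
\end{equation}

\begin{lem}\label{LemOrdinaryPrime}
Assume that $\alpha_f$ is not a root of unity. Then $\Fc_f$ is divisible by a prime $v$ of $k$ whose residue characteristic $p$ splits in $K$. For such a $v$, the reduction of $j$ modulo $v$ is the invariant of an ordinary curve with endomorphism ring $\cO_{f'}$, where $f'$ is the prime-to-$p$ part of $f$.
\end{lem}
\begin{proof}
By \eqref{EqAlphaIdeal} we have $\Fa_f\ne\ol\Fa_f$. Inert and ramified primes of $K$ are fixed by complex conjugation, so $\Fa_f$ is divisible by a split prime. This gives $v$. As $v\nmid\Fd$, the number $j$ is integral at $v$ and its reduction is a root of $H_f$. We conclude by Theorem~\ref{ThmDeuring}(ii).
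\end{proof}

\section{Auxiliary primes}\label{SectionAuxiliary}
This section contains three applications of the Chebotarev density theorem. The first two produce the prime $\ell$, and the third produces the primes $q$. For a prime $\ell\ge5$, write $S_\ell\subseteq\FF_{\ell^2}$ for the set of supersingular invariants in characteristic $\ell$. If $\ell$ is inert in $K$, we identify $\FF_{\ell^2}$ with $\cO_K/\ell\cO_K$.

\subsection{Inert primes of supersingular reduction}
The primes of $k$ above an inert prime have degree at least $2$, so they are negligible when ordered by norm. We need a statement about the rational primes below them.

\begin{lem}\label{LemDensityZero}
Let $j$ be admissible. For all primes $\ell$ inert in $K$, outside a set of density zero, the polynomials $F$ and $\ol F$ are integral at $\ell$ and their reductions have no root in $S_\ell$.
\end{lem}
\begin{proof}
The set $S_\ell$ is stable under Frobenius, which exchanges the reductions of $F$ and $\ol F$. So it suffices to treat $F$. We may discard finitely many $\ell$ throughout.

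Let $E$ be an elliptic curve over $k$ with invariant $j$, and let $\sigma\colon\Gal(\oQ/k)\to\mathrm{PGL}_2(\ZZ_2)$ be its projective $2$-adic representation. Since $E$ has no complex multiplication, $\sigma$ has open image \cite[Ch.~IV, $\mathsection$2.2]{Serre68}. Let $\Omega$ be the Galois closure over $\QQ$ of the extension of $k$ cut out by $\sigma$. It is ramified at finitely many primes, and $G:=\Gal(\Omega/\QQ)$ is a compact $2$-adic Lie group. We view $\sigma$ as a representation of the open subgroup $H:=\Gal(\Omega/k)$, and set
\[
\cC:=\{\tau\in G:\ \tau^2\in H,\ \sigma(\tau^2)=1\}.
\]

Suppose that $F$ has a root $s\in S_\ell$ modulo $\ell$. For $\ell$ large, this root corresponds to a prime $v$ of $k$ with residue field $\FF_{\ell^2}$, at which $E$ has good reduction with invariant $s\ne0,1728$. Multiplication by $\ell$ on $E_v$ is purely inseparable of degree $\ell^2$, and $\mathrm{Aut}(E_v)=\{\pm1\}$. So the Frobenius endomorphism of $E_v$ is $\pm\ell$. If $\tau\in G$ is the Frobenius element of a prime of $\Omega$ above $v$, then $\tau^2\in H$ is its Frobenius element over $k$. Hence $\tau\in\cC$.

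\vskip 0.3em
\noindent\textbf{Claim:} $\cC$ has Haar measure zero.
\vskip 0.3em

The set $\cC$ is locally defined by analytic equations. If it had positive measure, it would therefore contain a coset $\tau U$, with $U\subseteq H$ open and normal in $G$. For $u\in U$ we have $(\tau u)^2=\tau^2\,(\tau^{-1}u\tau)\,u$, and so
\[
\sigma(\tau^{-1}u\tau)=\sigma(u)^{-1}.
\]
Then $u\mapsto\sigma(u)^{-1}$ is a homomorphism on $U$, so $\sigma(U)$ is abelian. This is impossible since $\sigma(U)$ is open in $\mathrm{PGL}_2(\ZZ_2)$, and the claim follows.

The closed set $\cC$ is stable under conjugation by $H$, so it has finitely many conjugates in $G$. Their union is closed, stable under conjugation, and of measure zero. By the Chebotarev theorem, the primes whose Frobenius class lies in this union have density zero.
\end{proof}

\subsection{Power residues of elements of norm one}

\begin{lem}\label{LemKummer}
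Let $m\ge5$ be a prime not dividing $d$. Let $\alpha\in K^*$ satisfy $\alpha\ol\alpha=1$, and assume that $\alpha$ is not an $m$-th power in $K$. Then there is a set of positive density of primes $\ell$, inert in $K$, such that $\alpha$ is not an $m$-th power in $\FF_{\ell^2}^*$.
\end{lem}
\begin{proof}
Let $\zeta$ be a primitive $m$-th root of unity and let $\gamma^m=\alpha$. The degree $[K(\zeta):K]$ is prime to $m$, so $\alpha$ is not an $m$-th power in $K(\zeta)$. Thus $L:=K(\zeta,\gamma)$ has degree $m$ over $K(\zeta)$. It is Galois over $\QQ$ because $\ol\alpha=\alpha^{-1}$.

Complex conjugation on $K(\zeta)$ has $m$ extensions to $L$, and they send $\gamma$ to the $m$ roots of $\alpha^{-1}$. Let $\tau$ be the one with $\tau(\gamma)=\zeta\gamma^{-1}$. Then
\[
\tau^2(\zeta)=\zeta,\qquad\tau^2(\gamma)=\zeta^{-2}\gamma.
\]
So $\tau^2$ fixes no root of $X^m-\alpha$. If $\ell$ is large and has Frobenius element $\tau$, then $\ell$ is inert in $K$ and $\tau^2$ is a Frobenius element of $\ell\cO_K$. Hence $X^m-\alpha$ has no root in $\FF_{\ell^2}$.
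\end{proof}

\subsection{Hecke operators on supersingular points}
For $q\ne\ell$, the operator $T_q$ acts on the free abelian group $\ZZ[S_\ell]$ by a Brandt matrix. Let $\TT\subseteq\mathrm{End}(\ZZ[S_\ell])$ be the ring generated by these operators. We use the following results of Eichler; see \cite[$\mathsection$1--5]{Gross}. The algebra $\TT\otimes\QQ$ is a product of number fields. Every ring homomorphism $\TT\to\CC$ is given either by $T_q\mapsto q+1$, or by $T_q\mapsto a_q(g)$ for a normalized newform $g$ of weight $2$ on $\Gamma_0(\ell)$.

\begin{lem}\label{LemTq}
Let $\ell\ge5$ and $m$ be primes not dividing $d$. Then there is a set of positive density of primes $q$, inert in $K$, such that $q\equiv1\pmod m$ and $T_q$ acts as multiplication by $2$ on $\ZZ[S_\ell]/m\ZZ[S_\ell]$.
\end{lem}
\begin{proof}
Let $\widetilde\TT$ be the maximal order of $\TT\otimes\QQ$. Write $[\widetilde\TT:\TT]=m^rc$ with $m\nmid c$, and set $m':=m^{r+1}$. Let $J$ be the Jacobian of $X_0(\ell)$, and let $L$ be the field generated by $J[m']$ and the $m'$-th roots of unity. It is Galois over $\QQ$ and unramified outside $\ell m$. As $K$ is ramified at a prime not dividing $\ell m$, we have $K\cap L=\QQ$. So the primes $q\nmid\ell m$ which split completely in $L$ and are inert in $K$ have positive density.

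For such a $q$ we have $q\equiv1\pmod{m'}$, and the Frobenius at $q$ acts trivially on $J[m']$. By the Eichler--Shimura relation, $T_q-2$ kills $J[m']$, so it is divisible by $m'$ in $\mathrm{End}(J)$. Hence $(a_q(g)-2)/m'$ is an algebraic integer for every newform $g$ as above. The number $(q+1-2)/m'$ is an integer too. Thus $(T_q-2)/m'\in\widetilde\TT$, and therefore $c\,(T_q-2)\in m\TT$. As $c$ is prime to $m$, the lemma follows.
\end{proof}

\section{Frobenius fields of unbalanced invariants}\label{SectionEuclid}
We now prove Theorem~\ref{ThmEuclidIntro}, in a form which also controls the endomorphism rings of the reductions. We keep the notation of $\mathsection$\ref{SubsectionAlpha}.

\begin{teo}\label{ThmEuclid}
Let $j$ be admissible, and let $f$ be such that $\alpha_f$ is not a root of unity. Then there exist a constant $C>0$ and a set $\cQ$ of primes not dividing $f$, of positive density, with the following property. For each $q\in\cQ$ there is a prime $v_q$ of $k=\QQ(j)$ such that:
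\begin{enumerate}
\item[(i)] the reduction of $j$ modulo $v_q$ is the invariant of an ordinary curve with endomorphism ring $\cO_{f'q}$, for some divisor $f'$ of $f$;
\item[(ii)] $\log\Nm v_q\le Cq\log q$.
\end{enumerate}
\end{teo}

\begin{proof}[Proof of Theorem~\ref{ThmEuclid} implying Theorem~\ref{ThmEuclidIntro}]
By (i), the primes $v_q$ are pairwise distinct. Let $E$ be an elliptic curve with invariant $j$ over a number field $k'\supseteq k$, and choose a prime $v'_q$ of $k'$ above each $v_q$. For all but finitely many $q$, the curve $E$ has good reduction at $v'_q$. By (i), this reduction is ordinary with Frobenius field $K$. By (ii), we have $\Nm v'_q\le X$ as soon as $[k':k]\,Cq\log q\le\log X$. Since $\cQ$ has positive density, there are $\gg\log X/(\log\log X)^2$ such $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmEuclid}]
We start by choosing the auxiliary primes. The element $\alpha_f$ has a non-zero valuation at some prime of $K$. Let $m\ge5$ be a prime dividing neither this valuation nor $d$. Then $\alpha_f$ is not an $m$-th power in $K$. By Lemma~\ref{LemDensityZero} and Lemma~\ref{LemKummer}, there is a prime $\ell\ge5$, inert in $K$, such that
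\begin{itemize}
\item $F$ and $\ol F$ are integral at $\ell$, and their reductions have no root in $S_\ell$;
\item $\alpha_f$ is not an $m$-th power in $\FF_{\ell^2}^*$.
\end{itemize}
Note that $\beta$ and all the $\alpha_{f''}$, for $f''\ge 1$, are units at $\ell$, since they have norm $1$ and $\ell$ is inert. Let $\cQ$ be the set given by Lemma~\ref{LemTq}, with the divisors of $f\ell$ removed.

\vskip 0.3em
\noindent\textbf{Claim:} For each $q\in\cQ$, the element $\alpha_{fq}$ is not a root of unity.
\vskip 0.3em

Fix a prime of $\oQ$ above $\ell$. By Theorem~\ref{ThmDeuring}(i), reduction modulo this prime defines a homomorphism $\red$ from the group of divisors supported on $K$-singular moduli to $\ZZ[S_\ell]$. It commutes with $T_q$, because $\Phi_q(x,Y)$ is monic. By the choice of $\ell$, we can define a homomorphism
\[
\varphi\colon\ZZ[S_\ell]\longrightarrow\FF_{\ell^2}^*,\qquad[s]\longmapsto F(s)/\ol F(s).
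\]
For every divisor $Z$ supported on $K$-singular moduli, the reduction of $\rho(Z)$ is $\varphi(\red\,Z)$.

By Lemma~\ref{LemHecke}, we have
\[
\alpha_{fq}^w=\rho(T_qZ_f)\,\beta^{-(q+1)h_f/h_1}.
\]
Now $T_q\,\red\,Z_f\equiv2\,\red\,Z_f$ and $q+1\equiv2$ modulo $m$. So in the group $\FF_{\ell^2}^*/(\FF_{\ell^2}^*)^m$ we get
\[
\alpha_{fq}^w=\varphi(\red\,Z_f)^2\,\beta^{-2h_f/h_1}=\alpha_f^2.
\]
The right hand side is non-trivial, since $m$ is odd. So $\alpha_{fq}$ is not an $m$-th power modulo $\ell$. On the other hand every root of unity of $K$ is an $m$-th power, since $m\ge5$. This proves the claim.

Apply Lemma~\ref{LemOrdinaryPrime} to the conductor $fq$. We get a prime $v_q$ dividing $\Fc_{fq}$, whose residue characteristic $p$ splits in $K$. As $q$ is inert, $p\ne q$. So the prime-to-$p$ part of $fq$ is $f'q$ with $f'\mid f$. This proves (i).

It remains to bound $\Nm v_q$. The ideal $\Fc_{fq}$ is the numerator of $H_{fq}(j)$. So $\log\Nm v_q$ is at most $[k:\QQ]$ times the logarithmic Weil height of $H_{fq}(j)$. By Lemma~\ref{LemHecke},
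\[
H_{fq}(j)^w=\prod_{x\in Z_f}\Phi_q(x,j).
\]
Here $j$ and $Z_f$ are fixed. The polynomial $\Phi_q$ has degree $q+1$ in each variable, and its coefficients are $\exp(O(q\log q))$ by Cohen \cite{Cohen}. Hence the height of $H_{fq}(j)$ is $O(q\log q)$. This proves (ii).
\end{proof}

\section{Finiteness of balanced invariants}\label{SectionFinite}
This section is devoted to the following statement.

\begin{teo}\label{ThmFinite}
For each $n\ge1$, there are only finitely many balanced admissible numbers of degree $n$.
\end{teo}

We will deduce it from a statement over function fields, Proposition~\ref{PropFunctionField}. In this section $\mathbf j$ denotes the modular function on the upper half plane. The main input is the following theorem.

\begin{teo}[Andr\'e, \cite{Andre}]\label{ThmAndre}
Let $Y\subseteq\CC^2$ be an irreducible curve containing infinitely many points whose two coordinates are singular moduli. Then $Y$ is a horizontal line, a vertical line, or the curve $\Phi_N=0$ for some $N\ge1$.
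\end{teo}

\subsection{Conductors in an isogeny class}

\begin{lem}\label{LemConductor}
Let $N\ge1$, let $M$ be a positive multiple of $N!$, and set $\tau_M:=M\sqrt d$. Let $a,e\ge1$ and $0\le b<e$ be integers with $ae\le N$. Then $\mathbf j\big((a\tau_M+b)/e\big)$ is a $K$-singular modulus. Its conductor is at least $2M/N$, with equality if and only if $(a,b,e)=(1,0,N)$.
\end{lem}
\begin{proof}
The number $(a\tau_M+b)/e$ is a root of
\[
e^2X^2-2be\,X+(b^2-a^2M^2d),
\]
which has discriminant $4a^2e^2M^2d$. Since $e\mid M$, the content of this polynomial is $\gcd(e^2,2be,b^2)=\gcd(b,e)^2$. So the conductor is $2Mae/\gcd(b,e)^2$. It is at least $2Ma/e$, with equality if and only if $b=0$. Finally $a/e\ge1/N$, with equality if and only if $a=1$ and $e=N$.
\end{proof}

\subsection{Class polynomials over function fields}

\begin{prop}\label{PropFunctionField}
Let $B$ be a smooth projective irreducible complex curve. Let $c_1,\dots,c_r$ be pairwise distinct rational functions on $B$, not all constant, and assume that none of them is a constant $K$-singular modulus. Let $\mu_1,\dots,\mu_r$ be non-zero integers. Then for every finite set $\Sigma\subseteq B$ there exists $f\ge1$ such that
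\[
\prod_{i=1}^rH_f(c_i)^{\mu_i}
\]
has a zero or a pole outside $\Sigma$.
\end{prop}
\begin{proof}
We may assume that $c_1$ is not constant. Let $I$ be the set of indices $i$ such that $\Phi_{N_i}(c_1,c_i)=0$ for some $N_i\ge1$. It contains $1$. Set $N:=\max_{i\in I}N_i$.

For $i\notin I$, only finitely many $t\in B$ are such that $c_1(t)$ and $c_i(t)$ are both $K$-singular moduli. This holds by hypothesis if $c_i$ is constant, and by Theorem~\ref{ThmAndre} otherwise. We enlarge $\Sigma$ so that it contains these points and the poles of all the $c_i$. Let $Y\subseteq\CC^I$ be the Zariski closure of the image of $B\smallsetminus\Sigma$ under $(c_i)_{i\in I}$. It is an irreducible curve, and this image contains all but finitely many of its points.

Next we parametrize $Y$ by modular functions. The polynomial $\Phi_{N_i}(\mathbf j(\tau),\cdot)$ splits over the field of modular functions. Its roots are of the form $\mathbf j((a\tau+b)/e)$ with $ae=N_i$ and $0\le b<e$, and $\mathrm{SL}_2(\ZZ)$ permutes them transitively. So the assignment $c_1\mapsto\mathbf j(\tau)$ extends to a $\CC$-embedding of the field $\CC(c_i:i\in I)$, of the form
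\[
c_i\longmapsto\mathbf j\big((a_i\tau+b_i)/e_i\big),\qquad a_ie_i=N_i,\quad0\le b_i<e_i.
\]
The triples $(a_i,b_i,e_i)$ are pairwise distinct because the $c_i$ are. After composing with an element of $\mathrm{SL}_2(\ZZ)$, we may assume that $(a_{i_0},b_{i_0},e_{i_0})=(1,0,N)$ for some $i_0\in I$. These modular functions define a map from the upper half plane to $Y$.

The values $\mathbf j(\tau_M)$ are pairwise distinct. So for a large multiple $M$ of $N!$, there exists $t\in B\smallsetminus\Sigma$ with
\[
c_i(t)=\mathbf j\big((a_i\tau_M+b_i)/e_i\big)\qquad\text{for all }i\in I.
\]
Set $f:=2M/N$. By Lemma~\ref{LemConductor}, we have $c_{i_0}(t)\in Z_f$, and $c_i(t)\notin Z_f$ for the other $i\in I$. For $i\notin I$ we also have $c_i(t)\notin Z_f$, since $c_1(t)$ is a $K$-singular modulus and $t\notin\Sigma$. Thus $H_f(c_{i_0})$ vanishes at $t$, while all the other $H_f(c_i)$ are units at $t$. As $\mu_{i_0}\ne0$, the product has a zero or a pole at $t$.
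\end{proof}

\subsection{Proof of Theorem~\ref{ThmFinite}}
Let $P\cong\CC^n$ be the space of monic complex polynomials of degree $n$. For each $f$, the formula $R_f(F):=\prod_{x\in Z_f}F(x)$ defines a polynomial function on $P$.

Suppose that there are infinitely many balanced numbers of degree $n$. Their minimal polynomials over $K$ give an infinite set $\Xi$ of points $(F,G)=(F,\ol F)$ of $P\times P$. By \eqref{EqBalanced}, these points satisfy
\begin{equation}\label{EqClosed}
\left(R_f(F)\,R_1(G)^{h_f/h_1}\right)^{12}=\left(R_f(G)\,R_1(F)^{h_f/h_1}\right)^{12}\qquad\text{for all }f\ge1.
\end{equation}
So \eqref{EqClosed} holds on the Zariski closure of $\Xi$. This closure has a component of positive dimension, and hence it contains an irreducible curve $B_0$ passing through a point of $\Xi$. At that point $F$ and $G$ are coprime, and all the $R_f(F)$ and $R_f(G)$ are non-zero. So the same is true at the generic point of $B_0$.

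Let $B$ be the smooth projective curve whose function field is a splitting field of $FG$ over $\CC(B_0)$. Let $c_1,\dots,c_r$ be the distinct roots of $FG$. As $F$ and $G$ are coprime, we can write
\[
F/G=\prod_{i=1}^r(X-c_i)^{\mu_i}\qquad\text{with all }\mu_i\ne0,\quad\sum_i\mu_i=0.
\]
The $c_i$ are not all constant, since $B_0$ is a curve. None of them is a constant $K$-singular modulus, since $R_f(F)R_f(G)\ne0$ for all $f$. Finally
\[
R_f(F)/R_f(G)=\prod_{i=1}^rH_f(c_i)^{\mu_i}.
\]
By \eqref{EqClosed}, the divisor of this function is $h_f/h_1$ times the divisor of the corresponding function for $f=1$. So its support lies in a finite set independent of $f$. This contradicts Proposition~\ref{PropFunctionField}.\qed

\subsection{Conclusion for Theorem~\ref{ThmMain}}
Let $\mathcal E(K,n)$ be the set of balanced admissible numbers of degree $n$. It is finite by Theorem~\ref{ThmFinite}. If $E$ is as in Theorem~\ref{ThmMain}, then $j(E)$ is admissible and not balanced. We saw in $\mathsection$\ref{SubsectionAlpha} that $E$ has no complex multiplication, and Theorem~\ref{ThmEuclidIntro} gives \eqref{EqMain}.\qed

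\section{The Gaussian field}\label{SectionGauss}
In this last section $K=\QQ(i)$. Theorem~\ref{ThmGauss} follows from Theorem~\ref{ThmEuclidIntro} and the next proposition.

\begin{prop}
No element of $\QQ(i)\smallsetminus\QQ$ is balanced.
\end{prop}
\begin{proof}
The class polynomials of discriminants $-4$, $-16$, $-36$ and $-64$ are
\begin{align*}
H_1&=X-1728, & H_3&=X^2-153542016\,X-1790957481984,\\
H_2&=X-287496, & H_4&=X^2-82226316240\,X-7367066619912.
\end{align*}
Suppose that $j\in\QQ(i)\smallsetminus\QQ$ is balanced, and set $u_f:=H_f(j)/H_1(j)^{h_f}$. By \eqref{EqRho} and \eqref{EqBalanced}, the quotient $u_f/\ol u_f$ is a power of $i$. This means that $u_f$ lies in
\[
D:=\{x+iy:\ x,y\in\QQ,\ xy(x-y)(x+y)=0\}.
\]
Set $t:=u_2$. Then $t\notin\QQ$ and $1/(j-1728)=(1-t)/285768$. Substituting, we find that $3^9u_3$ and $8u_4$ are of the form $-c+bt-at^2$, with
\[
\begin{array}{c|ccc}
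f & a & b & c\\ \hline
3 & 2^{12}\cdot11^2 & 2^9\cdot22591 & 11^3\cdot19^2\cdot23\\
4 & 11^4 & 2\cdot1165593 & 3^2\cdot19^2\cdot23\cdot31
\end{array}
\]
The set $D$ is stable under complex conjugation. So we may assume that $t=\lambda i$ or $t=\lambda(1+i)$, with $\lambda\in\QQ^*$.

Assume first that $t=\lambda i$. Then
\[
-c+bt-at^2=(a\lambda^2-c)+i\,b\lambda.
\]
If this lies in $D$, then $ac$ or $b^2+4ac$ is a square. For $f=4$ neither is a square, since $23$ divides $ac$ exactly once and $(b^2+4ac)/4\equiv2\pmod4$.

Assume next that $t=\lambda(1+i)$. Then
\[
-c+bt-at^2=(b\lambda-c)+i\,(b\lambda-2a\lambda^2).
\]
If this lies in $D$, then either $\lambda\in\{c/b,\ b/2a\}$, or one of $2ac$ and $b^2-2ac$ is a square. For $f=3$ the last two numbers have $2$-adic valuation $13$, and for $f=4$ they have $2$-adic valuation $1$. So they are not squares, and $\lambda$ belongs to both sets
\[
\left\{\frac{11051293}{11566592},\ \frac{22591}{1936}\right\}\qquad\text{and}\qquad\left\{\frac{2316537}{2331186},\ \frac{1165593}{14641}\right\}.
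\]
These numbers are approximately $0.955,\ 11.7$ and $0.994,\ 79.6$. The two sets are disjoint, which is a contradiction.
\end{proof}

\begin{thebibliography}{CFM05}

\bibitem[And98]{Andre}
Y.~Andr\'e, \textit{Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire}, J. Reine Angew. Math. \textbf{505} (1998), 203--208.

\bibitem[CD22]{CD}
F.~Campagna and G.~A. Dill, \textit{Around the support problem for Hilbert class polynomials}, arXiv:2204.13461.

\bibitem[Cha18]{Charles}
F.~Charles, \textit{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. \textbf{167} (2018), 2039--2072; arXiv:1411.2914.

\bibitem[Coh84]{Cohen}
P.~Cohen, \textit{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. \textbf{95} (1984), 389--402.

\bibitem[CFM05]{CFM}
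A.~C. Cojocaru, \'E.~Fouvry and M.~R. Murty, \textit{The square sieve and the Lang--Trotter conjecture}, Canad. J. Math. \textbf{57} (2005), 1155--1177.

\bibitem[Cor02]{Cornut}
C.~Cornut, \textit{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002), 495--523.

\bibitem[Cox89]{Cox}
D.~A. Cox, \textit{Primes of the form $x^2+ny^2$}, Wiley, 1989.

\bibitem[Elk87]{Elkies87}
N.~D. Elkies, \textit{The existence of infinitely many supersingular primes for every elliptic curve over $\QQ$}, Invent. Math. \textbf{89} (1987), 561--567.

\bibitem[Elk89]{Elkies89}
N.~D. Elkies, \textit{Supersingular primes for elliptic curves over real number fields}, Compositio Math. \textbf{72} (1989), 165--172.

\bibitem[Gro87]{Gross}
B.~H. Gross, \textit{Heights and the special values of $L$-series}, in Number theory (Montreal, 1985), CMS Conf. Proc. \textbf{7}, Amer. Math. Soc., 1987, 115--187.

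\bibitem[Lan87]{Lang}
S.~Lang, \textit{Elliptic functions}, second edition, Grad. Texts in Math. \textbf{112}, Springer, 1987.

\bibitem[LT76]{LT}
S.~Lang and H.~Trotter, \textit{Frobenius distributions in $\mathrm{GL}_2$-extensions}, Lecture Notes in Math. \textbf{504}, Springer, 1976.

\bibitem[Ser68]{Serre68}
J.-P. Serre, \textit{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Ser76]{Serre76}
J.-P. Serre, \textit{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. \textbf{22} (1976), 227--260.

\bibitem[TZ16]{TZ}
J.~Thorner and A.~Zaman, \textit{A Chebotarev variant of the Brun--Titchmarsh theorem and bounds for the Lang--Trotter conjectures}, arXiv:1606.09238.

\bibitem[Vat02]{Vatsal}
V.~Vatsal, \textit{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002), 1--46.

\bibitem[Wan26]{Wang}
T.~Wang, \textit{Prescribed complex multiplication in reductions of elliptic curves}, arXiv:2608.17639.

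\bibitem[Zyw15]{Zywina}
D.~Zywina, \textit{Bounds for the Lang--Trotter conjectures}, arXiv:1508.07682.

\end{thebibliography}

\end{document}
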